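\documentclass{article}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
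\newcommand{\bX}{\mathbf{X}}
\newcommand{\rW}{\mathrm{W}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\orb}{orb}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\title{Full Connes-embeddable factors whose theories have zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chifan, Ioana, and Kunnawalkam Elayavalli constructed a full $\mathrm{II}_1$ factor whose ultrapower has non-positive $1$-bounded entropy. Their bound is vacuous for a factor with no matrix approximations, and it has remained open whether a Connes-embeddable example exists. We show that every separable Connes-embeddable tracial $\rW^*$-algebra is contained in a full Connes-embeddable $\mathrm{II}_1$ factor $N$ such that every factor elementarily equivalent to $N$ has $1$-bounded entropy exactly zero. The entropy bound comes from making certain existential formulas with very few matrix solutions hold identically in $N$. We adjoin the witnesses by amalgamating over non-amenable subalgebras, and we prove that these amalgams are Connes-embeddable by means of tensor powers and Jucys--Murphy elements.
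\end{abstract}

\section{Introduction}

The purpose of this article is to solve a problem about ultrapowers of $\mathrm{II}_1$ factors, which can be phrased in terms of the entropy of model-theoretic types, introduced by Jekel in \cite{JekelFP,JekelCovering}. Property Gamma forces every type of a factor to have zero entropy. We prove that the converse fails among Connes-embeddable factors. Along the way, we obtain a permanence property of Connes-embeddability for a class of amalgamated free products over non-amenable subalgebras. The last section lists some questions that our method leaves open.

\subsection{Entropy and existential types}

All von Neumann algebras below carry a faithful normal tracial state $\tau$, all embeddings preserve it, and \emph{separable} refers to the predual. Fix a free ultrafilter $\cU$ on $\N$. An algebra is \emph{Connes-embeddable} if its separable subalgebras embed into $\prod_{n \to \cU} M_n(\C)$. This is a real restriction \cite{JNVWY}, and it depends only on the theory of the algebra in the continuous logic of \cite{FHS}. A $\mathrm{II}_1$ factor $N$ is \emph{full} if it does not have property Gamma; for separable $N$, this means that $N' \cap N^{\cU} = \C$.

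The $1$-bounded entropy $h(N)$ of Jung \cite{Jung} and Hayes \cite{Hayes} measures how many matrix approximations $N$ has up to unitary conjugacy. It is $+\infty$ for $L(\F_2)$ and for matrix ultraproducts. It is at least $0$ when $N$ is Connes-embeddable and is $-\infty$ otherwise.

Jekel \cite{JekelFP} attached microstate spaces to formulas with quantifiers. He identified Voiculescu's entropy in the presence \cite{Voiculescu} with the entropy of an existential type, and proved a variational principle for compact sets of types. The versions for $h$ are in \cite{JekelCovering}. He used these tools to find a type of large entropy, and hence an irreducible embedding into a matrix ultraproduct. We state our entropy bound in this language, for the set of all types of one complete theory.

\subsection{Full factors with ultrapowers of zero entropy}

If $N$ has property Gamma, then $h(N^{\cU}) \leq 0$. For a full factor, even one that has property (T) or a Cartan subalgebra, the usual estimates for $h(N)$ do not pass to the ultrapower, because they are not uniform over the unit ball.

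Chifan, Ioana, and Kunnawalkam Elayavalli \cite{CIKE} constructed the first full factor with $h(N^{\cU}) \leq 0$, by repeatedly joining pairs of unitaries with short chains of commuting Haar unitaries. These ``handle constructions'' were developed further in \cite{HI,KEP,GKEP,GJKEP}. They involve amalgamation over non-amenable subalgebras, and to our knowledge none of the resulting factors is known to be Connes-embeddable. The inequality $h(N^{\cU}) \leq 0$ might therefore have held only because there were no matrix approximations to count. More recently, Peterson \cite{Peterson} and Alekseev and Thom \cite{AT} distinguished many theories of full Connes-embeddable factors by rigidity arguments, but we know of no example there with $h(N^{\cU}) < \infty$.

This leaves the following problem: is there a full Connes-embeddable factor with $h(N^{\cU}) = 0$? We answer it affirmatively.

\begin{theorem} \label{thm:main}
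Every separable Connes-embeddable tracial $\rW^*$-algebra is contained in a separable, full, Connes-embeddable $\mathrm{II}_1$ factor $N$ such that $h(\tilde N) = 0$ for every $\tilde N \equiv N$. In particular, $h(N^{\cU}) = 0$. Moreover, any two unitaries $u, v \in N^{\cU}$ are joined by Haar unitaries $z_1, s, z_2 \in N^{\cU}$ with
\[
[u,z_1] = [z_1,s] = [s,z_2] = [z_2,v] = 0.
\]
\end{theorem}

Our chains have length four, one more than in \cite{CIKE,GKEP}. We do not decide whether the particular factors in those papers are Connes-embeddable.

\subsection{Amalgamation over non-amenable subalgebras}

Given $C \subseteq P$, the algebra $P *_C (C \otimes L(\Z))$ is obtained from $P$ by freely adjoining a Haar unitary that commutes with $C$. This operation preserves Connes-embeddability when $C$ is amenable \cite{BDJ}. The following theorem allows certain non-amenable $C$, and treats countably many of them at once. The algebra $\cE$ is defined precisely in \S\ref{sec:adjoin}.

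\begin{theorem} \label{thm:embeddable}
Let $M$ be a separable Connes-embeddable tracial $\rW^*$-algebra, and let $(A_i)_{i \in I}$ be a countable family of amenable subalgebras of $M$. Let $S = L(\Z)$. Then the algebra $\cE(M * S; (A_i * S)_{i \in I})$, obtained from $M * S$ by freely adjoining for each $i$ a Haar unitary commuting with $A_i * S$, is Connes-embeddable.
\end{theorem}

Nothing is assumed about the relative position of the $A_i$. The obvious model for $S$, an independent Haar random unitary, is of no use here. Together with a diffuse $A_i$, it generates an algebra of large entropy, whose commutant is therefore trivial \cite{Voiculescu,JekelFP}. We instead approximate a generator of $S$ by a normalized sum of transpositions acting on a tensor power of $M$, following Biane's permutation model for semicircular variables \cite{Biane}. This places every $A_i * S$ inside an ultraproduct of amenable algebras, in a commuting square with $M * S$. Passing from commuting squares to embeddings of amalgams is a known technique; see Gao and Junge \cite{GJ}. What we need, and what the permutation model provides, is a single embedding of $M * S$ that works for all $A_i$.

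\subsection{Outline}

In \S\ref{sec:entropy}, we express the entropy of a theory in terms of existential formulas and exhibit formulas of arbitrarily small entropy. In \S\ref{sec:adjoin}, we adjoin witnesses for these formulas and compute the resulting bimodule, which will give fullness. Theorem \ref{thm:embeddable} is proved in \S\ref{sec:model} and Theorem \ref{thm:main} in \S\ref{sec:proof}. We close with questions in \S\ref{sec:questions}.

\section{The entropy of a theory} \label{sec:entropy}

\subsection{Definition}

We write $D(N)$ for the operator-norm unit ball of $N$, and $\norm{\bx}_2 = \max_i \norm{x_i}_2$ for a tuple $\bx$. For $\Omega \subseteq M_n(\C)^d$, let $K^{\orb}_\epsilon(\Omega)$ be the least number of closed $\norm{\cdot}_2$-balls of radius $\epsilon$ whose unitary conjugates cover $\Omega$.

Let $\bx \in D(N)^d$ and $\by \in D(N)^m$. For a neighborhood $\cO$ of the $*$-law of $(\bx,\by)$, let $\Gamma^{(n)}(\cO)$ be the set of tuples of $n \times n$ contractions whose $*$-law lies in $\cO$. Let $p$ be the projection onto the first $d$ coordinates. We use the following form of Hayes' definition (see \cite[Appendix A]{Hayes} and \cite{JekelCovering}):
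\[
h_\epsilon(\bx : N) = \inf_{\by, \cO} \limsup_{n \to \infty} \frac{1}{n^2} \log K^{\orb}_\epsilon \bigl( p[\Gamma^{(n)}(\cO)] \bigr), \qquad h(N) = \sup_{\bx,\epsilon} h_\epsilon(\bx:N).
\]

By an \emph{existential formula} we mean a predicate
\[
\phi^N(\bx) = \inf_{\by \in D(N)^m} \psi^N(\bx,\by),
\]
where $\psi$ is a continuous function of the $*$-law of $(\bx,\by)$. The minimum of finitely many existential formulas is existential. We may also quantify over unitaries, since they are exactly the elements $e^{\pi i \re y}$ with $y \in D(N)$.

\begin{definition}
For an existential formula $\phi$ in $d$ variables, let
\[
\Gamma^{(n)}(\phi) = \{ \bX \in D(M_n(\C))^d : \phi^{M_n(\C)}(\bX) < 1\}, \qquad h_\epsilon(\phi) = \limsup_{n \to \infty} \frac{1}{n^2} \log K^{\orb}_\epsilon(\Gamma^{(n)}(\phi)).
\]
\end{definition}

\subsection{Variational principle}

The next two statements adapt the identification of entropy in the presence with existential entropy, and the variational principle, from \cite[\S 3--4]{JekelFP} and \cite{JekelCovering}. We include the short proofs.

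\begin{lemma} \label{lem:presence}
We have $h_\epsilon(\bx:N) = \inf \{ h_\epsilon(\phi) : \phi \text{ existential}, \ \phi^N(\bx) < 1 \}$.
\end{lemma}

\begin{proof}
Suppose that $\phi = \inf_{\by} \psi$ and $\phi^N(\bx) < 1$. Choose $\by$ with $\psi^N(\bx,\by) < 1$. Then $\cO = \{\psi < 1\}$ is a neighborhood of the $*$-law of $(\bx,\by)$, and $p[\Gamma^{(n)}(\cO)] = \Gamma^{(n)}(\phi)$.

Conversely, given $\by$ and $\cO$, choose a continuous $\psi$ that vanishes at the $*$-law of $(\bx,\by)$ and equals $1$ outside $\cO$. Then $\phi = \inf_{\by} \psi$ satisfies $\phi^N(\bx) \leq 0$ and $\Gamma^{(n)}(\phi) \subseteq p[\Gamma^{(n)}(\cO)]$.
\end{proof}

\begin{proposition} \label{prop:variational}
For every tracial $\rW^*$-algebra $N$, every $d$, and every $\epsilon > 0$,
\[
\sup_{\tilde N \equiv N} \ \sup_{\bx \in D(\tilde N)^d} h_\epsilon(\bx : \tilde N) = \inf \Bigl\{ h_\epsilon(\phi) : \phi \text{ existential}, \ \sup_{\bx \in D(N)^d} \phi^N(\bx) < 1 \Bigr\}.
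\]
\end{proposition}

\begin{proof}
The value $\sup_{\bx} \phi^N(\bx)$ depends only on $\Th(N)$, so Lemma \ref{lem:presence} gives the inequality $\leq$.

For the other direction, let $c$ be a real number larger than the left-hand side. By Lemma \ref{lem:presence}, for each complete type $\mu$ of a $d$-tuple of contractions in a model of $\Th(N)$, there is an existential $\phi_\mu$ with $\mu(\phi_\mu) < 1$ and $h_\epsilon(\phi_\mu) < c$. The space of these types is compact, so finitely many of the open sets $\{\phi_\mu < 1\}$ cover it. Let $\phi$ be the minimum of the corresponding formulas. Its maximum over the type space is less than $1$. Since $\Gamma^{(n)}(\phi)$ is a finite union of sets $\Gamma^{(n)}(\phi_\mu)$, we also have $h_\epsilon(\phi) < c$.
\end{proof}

Thus all models of $\Th(N)$ have $h \leq 0$ exactly when, at each scale, $N$ identically satisfies existential formulas of arbitrarily small entropy. We now choose such formulas.

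\subsection{Formulas with few matrix solutions}

Call a unitary $W \in M_n(\C)$ \emph{$r$-flat} if $|\tr_n(W^k)| < 1/r$ for $1 \leq k \leq r$. The following estimate goes back in essence to \cite{Voiculescu}.

\begin{lemma} \label{lem:commutant}
Given $\epsilon, \eta > 0$, there is $r \in \N$ with the following property. For every $n$ and every $r$-flat $W \in M_n(\C)$, the contractions $X$ with $\norm{[X,W]}_2 \leq 1/r$ can be covered by at most $e^{\eta n^2}$ balls of radius $\epsilon$.
\end{lemma}

\begin{proof}
Choose $\theta \in (0,1)$ with $2 \theta \log(1 + 4/\epsilon) \leq \eta$. The closed set $\Delta = \{(\lambda,\lambda') \in \mathbb{T}^2 : |\lambda - \lambda'| \leq \theta\}$ has Haar measure less than $\theta$. Hence we can choose $r \geq 2/(\theta \epsilon)$ such that $(\nu \otimes \nu)(\Delta) \leq \theta$ for every probability measure $\nu$ on $\mathbb{T}$ whose first $r$ moments have modulus less than $1/r$.

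Diagonalize $W$, with eigenvalues $\lambda_1, \dots, \lambda_n$. Let $V$ be the span of the matrix units $E_{ab}$ with $(\lambda_a,\lambda_b) \in \Delta$, so that $\dim_{\C} V \leq \theta n^2$. A contraction $X$ with $\norm{[X,W]}_2 \leq 1/r$ lies within $1/(r\theta) \leq \epsilon/2$ of the $\norm{\cdot}_2$-unit ball of $V$. That ball has an $\epsilon/2$-net with at most $(1 + 4/\epsilon)^{2 \theta n^2}$ points.
\end{proof}

\begin{definition}
We say that $N$ has \emph{property (S)} if, for all unitaries $u_1, \dots, u_k \in N$ and all $\delta > 0$, there are Haar unitaries $s, z_1, \dots, z_k \in N$ with $[s,z_j] = 0$ and $\norm{[z_j,u_j]}_2 < \delta$ for every $j$.
\end{definition}

\begin{proposition} \label{prop:thin}
For every $d$ and all $\epsilon, \eta > 0$, there is an existential formula $\phi$ in $d$ variables such that $h_{2\epsilon}(\phi) \leq 4 d \eta$ and $\phi$ vanishes identically in every algebra with property (S). Consequently, if $N$ has property (S), then $h(\tilde N) \leq 0$ for every $\tilde N \equiv N$.
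\end{proposition}

\begin{proof}
Let $r$ be given by Lemma \ref{lem:commutant} for $(\epsilon,\eta)$, and let $r'$ be given by the same lemma for $(1/(8r),\eta)$. Define $\phi(\bx)$ as the infimum, over unitaries $s$, $z_1, \dots, z_{2d}$, and $u_1, \dots, u_{2d}$, of the maximum of the quantities
\begin{gather*}
\epsilon^{-1} \norm{x_i - (u_{2i-1} + u_{2i})/2}_2, \qquad 2r \norm{[z_j,u_j]}_2, \qquad 2r' \norm{[s,z_j]}_2, \\
r |\tau(z_j^k)| \quad (1 \leq k \leq r), \qquad r' |\tau(s^k)| \quad (1 \leq k \leq r').
\end{gather*}
Every contraction in a finite von Neumann algebra is the mean of two unitaries. Hence property (S) implies that $\phi$ vanishes identically.

Let $\bX \in \Gamma^{(n)}(\phi)$, with witnesses $S$, $Z_j$, $U_j$ that make each quantity less than $1$. After a simultaneous conjugation, $S$ is diagonal. The set of $r'$-flat diagonal unitaries contains a $1/(4r')$-net of at most $C^n$ points, where $C$ depends only on $r'$. If $S^0$ is the point of this net nearest to $S$, then $\norm{[S^0,Z_j]}_2 \leq 1/r'$.

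By the choice of $r'$, the set of $r$-flat unitaries $Z$ with $\norm{[S^0,Z]}_2 \leq 1/r'$ contains a $1/(4r)$-net of at most $e^{\eta n^2}$ points. If $Z_j^0$ is the point of this net nearest to $Z_j$, then $\norm{[Z_j^0,U_j]}_2 \leq 1/r$.

By the choice of $r$, the matrix $U_j$ now lies in one of at most $e^{\eta n^2}$ balls of radius $\epsilon$, which depend only on $Z_j^0$. The centers of these balls determine $\bX$ to within $2 \epsilon$. Therefore
\[
K^{\orb}_{2\epsilon}(\Gamma^{(n)}(\phi)) \leq C^n e^{4 d \eta n^2}.
\]
The last assertion follows from Proposition \ref{prop:variational}, because $d$, $\epsilon$, and $\eta$ are arbitrary.
\end{proof}

\section{Adjoining commutants} \label{sec:adjoin}

\subsection{Definition}

We use standard facts about amalgamated free products and bimodules, for which we refer to \cite{AP}. In particular, $Q *_P (P *_C D) = Q *_C D$ whenever $C \subseteq P \subseteq Q$ and $C \subseteq D$.

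\begin{definition}
Let $(C_i)_{i \in I}$ be a countable family of subalgebras of $P$. Put $P_i = P *_{C_i} (C_i \otimes L(\Z))$, and let $z_i \in P_i$ be the generator of $L(\Z)$. We define $\cE(P;(C_i)_{i \in I})$ to be the free product of the algebras $P_i$ with amalgamation over $P$.
\end{definition}

A word
\[
x_0 z_{i_1}^{k_1} x_1 \cdots z_{i_r}^{k_r} x_r \qquad (r \geq 1, \ k_j \neq 0, \ x_j \in P)
\]
is \emph{reduced} if $E_{C_{i_j}}(x_j) = 0$ whenever $1 \leq j < r$ and $i_j = i_{j+1}$.

\begin{observation} \label{obs:reduced}
Reduced words have trace zero in $\cE(P;(C_i))$. Conversely, suppose that a tracial $\rW^*$-algebra is generated by $P$ and by unitaries $z_i$ commuting with $C_i$, and that reduced words have trace zero in it. Then it is isomorphic to $\cE(P;(C_i))$.
\end{observation}

\begin{proof}
Split a reduced word into maximal blocks on which the index $i_j$ is constant. Each block lies in $P_i \ominus P$, so freeness over $P$ gives the first claim. For the converse, any word can be rewritten as an element of $P$ plus a sum of reduced words, using only the relations $[z_i,C_i] = 0$ and the maps $E_{C_i}$. The hypothesis therefore determines the trace.
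\end{proof}

\begin{lemma} \label{lem:amenablecase}
If $P$ is separable and Connes-embeddable and every $C_i$ is amenable, then $\cE(P;(C_i))$ is Connes-embeddable.
\end{lemma}

\begin{proof}
By \cite[Corollary 4.5]{BDJ}, a free product of two separable Connes-embeddable algebras, amalgamated over an amenable subalgebra, is Connes-embeddable. Since
\[
\cE(P;C_1,\dots,C_k) = \cE(P;C_1,\dots,C_{k-1}) *_{C_k} (C_k \otimes L(\Z)),
\]
induction settles the case of finite $I$. The general case follows by taking an increasing union.
\end{proof}

\subsection{Bimodules}

An $M$-$M$-bimodule is \emph{weakly coarse} if it is weakly contained in $L^2(M) \otimes L^2(M)$. This property passes to direct sums and to restrictions to subalgebras of $M$. The idea of proving fullness of a handle construction through weak coarseness is taken from \cite{GJKEP}.

\begin{proposition} \label{prop:coarse}
Let $(A_i)_{i \in I}$ be a countable family of amenable subalgebras of $M$, let $S = L(\Z)$, and let $\cE = \cE(M * S; (A_i * S)_{i \in I})$. Then $L^2(\cE) \ominus L^2(M)$ is a weakly coarse $M$-$M$-bimodule.
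\end{proposition}

\begin{proof}
Write $P = M * S$ and $C_i = A_i * S$. The bimodule $L^2(P) \ominus L^2(M)$ is a multiple of the coarse $M$-$M$-bimodule, so it suffices to treat $L^2(\cE) \ominus L^2(P)$.

Let $\cH_i$ be the closed span of the reduced words with $i_1 = i$. Let $\cK_i \subseteq \cH_i$ be the closed span of those that also have $x_0 = 1$. By Observation \ref{obs:reduced}, $L^2(\cE) \ominus L^2(P) = \bigoplus_i \cH_i$. Since $z_i$ commutes with $C_i$, the space $\cK_i$ is a $C_i$-$P$-bimodule. If $\xi$ and $\xi'$ are two of the words spanning $\cK_i$ and $x \in P \ominus C_i$, then $(\xi')^* x \xi$ is reduced and so has trace zero. Hence
\[
\cH_i \cong L^2(P) \otimes_{C_i} \cK_i.
\]

Next, $P = M *_{A_i} C_i$. Let $\cL_i \subseteq L^2(P)$ be the closed span of $C_i$ and of the alternating words that begin with a letter from $C_i \ominus A_i$. This is an $A_i$-$C_i$-bimodule. The space $M \cL_i$ spans $L^2(P)$, and $(M \ominus A_i) \cL_i$ is orthogonal to $\cL_i$. Thus $L^2(P) \cong L^2(M) \otimes_{A_i} \cL_i$ as $M$-$C_i$-bimodules, and so
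\[
\cH_i \cong L^2(M) \otimes_{A_i} \cJ_i, \qquad \text{where } \cJ_i = \cL_i \otimes_{C_i} \cK_i.
\]

Because $A_i$ is amenable, $L^2(A_i)$ is weakly contained in $L^2(A_i) \otimes L^2(A_i)$. Relative tensor products preserve weak containment, so $\cH_i$ is weakly contained in $L^2(M) \otimes \cJ_i$. The latter embeds into a multiple of the coarse $M$-$M$-bimodule.
\end{proof}

\section{Connes-embeddability through tensor powers} \label{sec:model}

\subsection{The permutation model}

For a tracial $\rW^*$-algebra $M$ and $m \in \N$, let
\[
W_m(M) = M^{\otimes \{0,\dots,m\}} \rtimes \operatorname{Sym}(\{0,\dots,m\}),
\]
with the canonical trace of the crossed product. We write $x^{(j)}$ for the copy of $x \in M$ in the $j$th tensor leg, and we identify $x$ with $x^{(0)}$. Let $t_j$ be the unitary corresponding to the transposition $(0\ j)$, and let
\[
J_m = \frac{1}{\sqrt{m}} \sum_{j=1}^m t_j
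\]
be the normalized Jucys--Murphy element. The algebra $W_m(M)$ embeds into a matrix algebra over $M^{\otimes(m+1)}$. It is therefore Connes-embeddable if $M$ is, and amenable if $M$ is.

Throughout this section, we regard $S = L(\Z)$ as generated by a standard semicircular element $\sigma$. The case $M = \C$ of the next lemma is due to Biane \cite{Biane}.

\begin{lemma} \label{lem:free}
For all $x_1, \dots, x_r \in M$,
\[
\lim_{m \to \infty} \tau(J_m x_1 J_m x_2 \cdots J_m x_r) = \tau_{M * S}(\sigma x_1 \sigma x_2 \cdots \sigma x_r).
\]
\end{lemma}

\begin{proof}
The trace on the left equals
\[
m^{-r/2} \sum_{j_1,\dots,j_r = 1}^m \tau(t_{j_1} x_1 \cdots t_{j_r} x_r).
\]
Each summand is bounded by $\prod_k \norm{x_k}$ and depends only on the partition of $\{1,\dots,r\}$ that records which indices coincide. It vanishes unless the permutation $t_{j_1} \cdots t_{j_r}$ is the identity. If some index occurs exactly once, then this permutation moves it. So only partitions without singletons contribute. In the limit only pair partitions survive, each with weight $1$.

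Fix a pair partition, and suppose that $j_k = j_{k+1} = j$. Then $t_j x_k t_j = x_k^{(j)}$, and no other factor involves the $j$th leg. We may therefore replace $t_j x_k t_j$ by the scalar $\tau(x_k)$. For a non-crossing pairing, repeating this step evaluates the trace completely. The result is the term for that pairing in the moment formula for a semicircular element free from $M$ \cite[Lectures 14 and 22]{NS}.

For a crossing pairing, the reduction stops at a nonempty word in which no two adjacent indices agree. In that word, choose positions $k < l$ with $j_k = j_l = j$ and $l - k$ minimal. The indices $j_{k+1}, \dots, j_{l-1}$ are distinct and differ from $j$, and there is at least one of them. Apply the transpositions to the point $j$ from right to left. The point is fixed until $t_{j_l}$ sends it to $0$. Then $t_{j_{l-1}}$ sends it to $j_{l-1}$, where it stays through the application of $t_{j_k}$. The remaining transpositions all fix $j$, so the point cannot return to $j$. The permutation is thus not the identity, and the term vanishes.
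\end{proof}

Let $f(t) = \max(-2,\min(t,2))$, and put $\sigma_m = f(J_m)$. The moments of $J_m$ converge to those of $\sigma$, whose spectrum is $[-2,2]$. Hence $\norm{J_m - \sigma_m}_q \to 0$ for every $q < \infty$. By H\"older's inequality, Lemma \ref{lem:free} also holds with $\sigma_m$ in place of $J_m$. We obtain an embedding
\begin{equation} \label{eq:iota}
\iota : M * S \to \cW(M) := \prod_{m \to \cU} W_m(M), \qquad \iota(x) = [x]_m \quad (x \in M), \qquad \iota(\sigma) = [\sigma_m]_m.
\end{equation}

\subsection{Commuting squares}

For a subalgebra $A \subseteq M$, we have $W_m(A) \subseteq W_m(M)$ and hence $\cW(A) \subseteq \cW(M)$. Since $\sigma_m \in W_m(\C)$, the map $\iota$ sends $A * S$ into $\cW(A)$.

\begin{proposition} \label{prop:square}
For every subalgebra $A \subseteq M$, we have $E_{\cW(A)} \circ \iota = \iota \circ E_{A * S}$.
\end{proposition}

\begin{proof}
Let $\hat M = M *_A M$, and let $\alpha, \beta : M \to \hat M$ be the two inclusions. They satisfy
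\[
\tau(\alpha(x)^* \beta(y)) = \tau(E_A(x)^* E_A(y)) \qquad (x, y \in M).
\]
They induce embeddings $W_m(M) \to W_m(\hat M)$ and $M * S \to \hat M * S$, which fix $\sigma_m$ and $\sigma$ respectively, and which we denote by the same letters. Checking on elementary tensors multiplied by permutations, we find that
\begin{equation} \label{eq:double1}
\tau(\alpha(X)^* \beta(X)) = \norm{E_{W_m(A)}(X)}_2^2 \qquad (X \in W_m(M)).
\end{equation}

Put $C = A * S$. In $\hat M * S = \hat M *_A C$, the algebras $\alpha(M)$, $\beta(M)$, and $C$ are free over $A$. Hence $\alpha(M * S)$ and $\beta(M * S)$ are free over $C$, and so
\begin{equation} \label{eq:double2}
\tau(\alpha(w)^* \beta(w)) = \norm{E_C(w)}_2^2 \qquad (w \in M * S).
\end{equation}

Now let $w$ be a polynomial in $\sigma$ and elements of $M$, and let $w_m$ be the same polynomial with $\sigma_m$ in place of $\sigma$. Lemma \ref{lem:free}, applied to $\hat M$, gives
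\[
\tau(\alpha(w_m)^* \beta(w_m)) \to \tau(\alpha(w)^* \beta(w)).
\]
By \eqref{eq:double1} and \eqref{eq:double2}, it follows that $\norm{E_{\cW(A)}(\iota(w))}_2 = \norm{E_C(w)}_2$. In other words, the orthogonal projections of $\iota(w)$ onto the nested subspaces $L^2(\iota(C)) \subseteq L^2(\cW(A))$ have the same norm. They must therefore coincide. Such polynomials $w$ are dense in $L^2(M * S)$, so the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thm:embeddable}}

\begin{proof}
Let
\[
\cE_m = \cE\bigl(W_m(M); (W_m(A_i))_{i \in I}\bigr),
\]
with adjoined unitaries $z_{i,m}$. Each $W_m(A_i)$ is amenable, so $\cE_m$ is Connes-embeddable by Lemma \ref{lem:amenablecase}. Hence so is $\prod_{m \to \cU} \cE_m$. This ultraproduct contains $\iota(M * S)$, with $\iota$ as in \eqref{eq:iota}, and it contains the unitaries $z_i = [z_{i,m}]_m$. Each $z_i$ commutes with $\cW(A_i)$, and therefore with $\iota(A_i * S)$.

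Suppose that $x \in M * S$ satisfies $E_{A_i * S}(x) = 0$. By Proposition \ref{prop:square}, $E_{\cW(A_i)}(\iota(x)) = 0$. So $\iota(x)$ has a bounded representative $(x_m)_m$ with $E_{W_m(A_i)}(x_m) = 0$ for all $m$. It follows that every reduced word in $\iota(M * S)$ and the $z_i$ is represented by a sequence of reduced words in the algebras $\cE_m$, and hence has trace zero. By Observation \ref{obs:reduced}, $\iota(M * S)$ and the $z_i$ generate a copy of $\cE(M * S; (A_i * S)_{i \in I})$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}} \label{sec:proof}

We prove a more precise statement, which includes an explicit spectral gap.

\begin{theorem} \label{thm:precise}
Let $M$ be a separable Connes-embeddable tracial $\rW^*$-algebra, and let $a, b$ be the standard generators of $L(\F_2)$. There is a separable Connes-embeddable $N \supseteq M * L(\F_2)$ with the following properties.
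\begin{enumerate}[(1)]
\item For every $x \in N$,
\[
(4 - 2\sqrt{3}) \norm{x - \tau(x)}_2^2 \leq \norm{[x,a]}_2^2 + \norm{[x,b]}_2^2.
\]
In particular, $N$ is a full $\mathrm{II}_1$ factor.
\item $N$ has property (S), and $h(\tilde N) = 0$ for every $\tilde N \equiv N$.
\item For all unitaries $u_1, \dots, u_k \in N^{\cU}$, there are Haar unitaries $s, z_1, \dots, z_k \in N^{\cU}$ with $[s,z_j] = [z_j,u_j] = 0$ for every $j$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $M_0 = M * L(\F_2)$. Given a separable $M_l$, choose a $\norm{\cdot}_2$-dense sequence $(v_{l,i})_{i \in \N}$ in its unitary group, and define
\[
M_{l+1} = \cE\bigl( M_l * S; \ (\rW^*(v_{l,i}) * S)_{i \in \N} \bigr).
\]
Let $N$ be the tracial inductive limit of the $M_l$. The algebras $\rW^*(v_{l,i})$ are abelian, so Theorem \ref{thm:embeddable} shows inductively that every $M_l$ is Connes-embeddable. Hence $N$ is separable and Connes-embeddable.

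(1) Let $B = L(\F_2)$. As a $B$-$B$-bimodule,
\[
L^2(N) \ominus L^2(B) = \bigl(L^2(M_0) \ominus L^2(B)\bigr) \oplus \bigoplus_{l \geq 0} \bigl( L^2(M_{l+1}) \ominus L^2(M_l) \bigr).
\]
The first summand is a multiple of the coarse bimodule, and the others are weakly coarse by Proposition \ref{prop:coarse}. So the conjugation representation of $\F_2$ on $L^2(N) \ominus L^2(B)$ is weakly contained in the regular representation. The same holds on $L^2(B) \ominus \C$, since nontrivial elements of $\F_2$ have cyclic centralizers.

Let $\pi$ be the conjugation representation on $L^2(N) \ominus \C$. By Kesten's theorem \cite{Kesten},
\[
\norm{\pi(a) + \pi(a)^* + \pi(b) + \pi(b)^*} \leq 2 \sqrt{3}.
\]
Expanding $\norm{\pi(a)\xi - \xi}_2^2 + \norm{\pi(b)\xi - \xi}_2^2$ for $\xi = x - \tau(x)$ gives the stated inequality. It implies that $\{a,b\}' \cap N^{\cU} = \C$.

(2) Let $u_1, \dots, u_k \in N$ be unitaries, and let $\delta > 0$. For large $l$, there are indices $i_j$ with $\norm{u_j - v_{l,i_j}}_2 < \delta/2$ for every $j$. Let $s$ be a Haar unitary in the copy of $S$ used to define $M_{l+1}$. Let $z_j \in M_{l+1}$ be the adjoined Haar unitary that commutes with $\rW^*(v_{l,i_j}) * S$. Then $[s,z_j] = 0$ and $\norm{[z_j,u_j]}_2 < \delta$, which proves property (S).

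By Proposition \ref{prop:thin}, $h(\tilde N) \leq 0$ whenever $\tilde N \equiv N$. Such an $\tilde N$ is Connes-embeddable, so we also have $h(\tilde N) \geq 0$.

(3) Represent each $u_j$ by a sequence of unitaries in $N$, and apply property (S) to the $n$th terms with $\delta = 1/n$.
\end{proof}

Theorem \ref{thm:main} follows, since $N^{\cU} \equiv N$ and its last assertion is the case $k = 2$ of (3).

\begin{remark}
The theory of $N$ is separated from every algebra of positive entropy by an explicit $\forall\exists$-sentence. Indeed, suppose that $h(P) > 0$, and choose $\bx \in D(P)^d$ and $\epsilon, \eta > 0$ with $h_{2\epsilon}(\bx : P) > 4 d \eta$. Let $\phi$ be the formula of Proposition \ref{prop:thin}. By Lemma \ref{lem:presence}, the sentence $\sup_{\bx} \phi(\bx)$ has value at least $1$ in $P$, whereas its value in $N$ is $0$. This applies to free group factors and to all matrix ultraproducts.
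\end{remark}

\section{Toward shorter chains and finer invariants} \label{sec:questions}

The unitaries $a$ and $b$ have trivial commutant in $N^{\cU}$, so they cannot be joined by a chain of length two. Thus the sequential commutation diameter of $N$, in the sense of \cite{KEP}, is three or four. A chain of length three would require the middle unitary $s$ to commute with one of the two endpoints, and the permutation model does not provide this.

\begin{question}
Is there a full Connes-embeddable factor of sequential commutation diameter three? Are the factors of \cite{CIKE,GKEP} Connes-embeddable?
\end{question}

The embedding in \cite{JekelFP} is irreducible because it has large entropy. In our models, by contrast, $M$ commutes with all of the other tensor legs, even though $N$ is full.

\begin{question}
Can a factor with property (S) embed into a matrix ultraproduct with trivial relative commutant?
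\end{question}

Finally, Proposition \ref{prop:variational} attaches the number $\sup_{\tilde N \equiv N} h(\tilde N)$ to each complete theory. Among full Connes-embeddable factors, it takes the value $\infty$ and, by Theorem \ref{thm:main}, the value $0$.

\begin{question}
Does this invariant take any other value? Can it be strictly larger than $h(N)$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AT}
V.~Alekseev and A.~Thom.
The metric theory of tracial matrix algebras does not converge.
arXiv:2611.22822, 2026.

\bibitem{AP}
C.~Anantharaman and S.~Popa.
\emph{An introduction to $\mathrm{II}_1$ factors}.
Book preprint.

\bibitem{Biane}
P.~Biane.
Permutation model for semi-circular systems and quantum random walks.
\emph{Pacific J. Math.}, 171:373--387, 1995.

\bibitem{BDJ}
N.~P. Brown, K.~J. Dykema, and K.~Jung.
Free entropy dimension in amalgamated free products.
\emph{Proc. London Math. Soc.}, 97:339--367, 2008.

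\bibitem{CIKE}
I.~Chifan, A.~Ioana, and S.~Kunnawalkam Elayavalli.
An exotic $\mathrm{II}_1$ factor without property Gamma.
\emph{Geom. Funct. Anal.}, 33:1243--1265, 2023.

\bibitem{FHS}
I.~Farah, B.~Hart, and D.~Sherman.
Model theory of operator algebras II: model theory.
\emph{Israel J. Math.}, 201:477--505, 2014.

\bibitem{GJKEP}
D.~Gao, D.~Jekel, S.~Kunnawalkam Elayavalli, and G.~Patchell.
Exotic full factors via weakly coarse bimodules.
arXiv:2602.00930, 2026.

\bibitem{GKEP}
D.~Gao, S.~Kunnawalkam Elayavalli, and G.~Patchell.
3-handle construction on $\mathrm{II}_1$ factors.
arXiv:2504.02003, 2025.

\bibitem{GJ}
W.~Gao and M.~Junge.
Relative embeddability of von Neumann algebras and amalgamated free products.
Preprint, 2020.

\bibitem{Hayes}
B.~Hayes.
1-bounded entropy and regularity problems in von Neumann algebras.
\emph{Int. Math. Res. Not.}, 2018(1):57--137, 2018.

\bibitem{HI}
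C.~Houdayer and A.~Ioana.
Asymptotic freeness in tracial ultraproducts.
\emph{Forum Math. Sigma}, 12, 2024.

\bibitem{JekelCovering}
D.~Jekel.
Covering entropy for types in tracial $\rW^*$-algebras.
arXiv:2204.02582, 2022.

\bibitem{JekelFP}
D.~Jekel.
Free probability and model theory of tracial $\rW^*$-algebras.
arXiv preprint, August 2022.

\bibitem{JNVWY}
Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright, and H.~Yuen.
MIP$^*$=RE.
arXiv:2001.04383, 2020.

\bibitem{Jung}
K.~Jung.
Strongly 1-bounded von Neumann algebras.
\emph{Geom. Funct. Anal.}, 17:1180--1200, 2007.

\bibitem{Kesten}
H.~Kesten.
Symmetric random walks on groups.
\emph{Trans. Amer. Math. Soc.}, 92:336--354, 1959.

\bibitem{KEP}
S.~Kunnawalkam Elayavalli and G.~Patchell.
Sequential commutation in tracial von Neumann algebras.
\emph{J. Funct. Anal.}, 288, 2025.

\bibitem{NS}
A.~Nica and R.~Speicher.
\emph{Lectures on the Combinatorics of Free Probability}.
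Cambridge University Press, 2006.

\bibitem{Peterson}
J.~Peterson.
On ultraproduct approximations and property (T) factors.
arXiv:2605.16669, 2026.

\bibitem{Voiculescu}
D.~Voiculescu.
The analogues of entropy and of Fisher's information measure in free probability theory, III: The absence of Cartan subalgebras.
\emph{Geom. Funct. Anal.}, 6:172--199, 1996.

\end{thebibliography}

\end{document}
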